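\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\P{\mathbb P}
\def\d{{\rm d}}
\def\<{\langle}
\def\>{\rangle}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cL{\mathcal L}
\def\cW{\mathcal W}
\def\sD{\mathsf D}
\def\sE{\mathsf E}
\def\sF{\mathsf F}
\def\sT{\mathsf T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Failure of the energy equality and of the Freidlin--Wentzell principle\\ for the 3D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

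\begin{abstract}
We construct a Leray--Hopf solution of the three-dimensional Navier--Stokes equations, with an arbitrarily small force in the natural class $L^2_tH^{-1}_x$, that violates the energy equality. The solution is smooth in space until a finite time, at which almost all of its energy concentrates at one point and disappears without having been dissipated by viscosity. The construction works for the dissipation $(-\Delta)^\alpha$ with any $1\le\alpha<5/4$. These forced equations are the skeleton equations of the Navier--Stokes system with thermal noise. We deduce that, for $\alpha\geq1$, its stationary solutions satisfy the large deviation principle with the Freidlin--Wentzell action if and only if $\alpha\ge5/4$. Below this exponent, and in particular for the ordinary Navier--Stokes equations, the quasi-potential is not the rate function of the invariant measures.
\end{abstract}

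\section{Introduction}

Stochastic partial differential equations with small noise are the standard model for fluctuations in a viscous fluid. This paper asks whether the Freidlin--Wentzell large deviation principle (LDP) holds for the stationary solutions of the three-dimensional equations
\[
\d X_t+\big[(-\Delta)^\alpha X_t+\Pi\dv(X_t\otimes X_t)\big]\,\d t=\sqrt{2\epsilon}\,(-\Delta)^{\alpha/2}\,\d\cW_t .
\]
Here $\Pi$ is the Leray projection, $\cW$ is a cylindrical Wiener process, and a frequency cutoff is removed as $\epsilon\to0$; see Section \ref{sec:setting}. For $\alpha=1$ this is the Landau--Lifshitz model of a fluid in thermal equilibrium.

Much is known when the equation fits the variational framework. For the invariant measures of the 2D Navier--Stokes equations, see Brze\'zniak and Cerrai \cite{BC} and Martirosyan \cite{Mar}. Noise with vanishing correlation length was treated by Cerrai and Debussche \cite{CD} and by Cerrai and Paskal \cite{CP}. Liu, Tang and Zhang \cite{LTZ} proved an LDP for the stationary solutions of a class of locally monotone equations, and obtained the LDP for invariant measures by contraction. Bai, Feng and Zhao \cite{BFZ} have since given a general theorem for dynamics with one attracting equilibrium. The three-dimensional fluid example of \cite{LTZ} has the exponent $\alpha=5/4$ of Lions \cite{Lions69}, the smallest for which that framework applies.

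For $\alpha=1$ the problem goes back to Quastel and Yau \cite{QY}, who derived the action functional from a lattice gas. Gess, Heydecker and Wu \cite{GHW} obtained the corresponding functional from the Landau--Lifshitz equations. Both works prove the upper bound in general, and the lower bound only for paths that can be approximated by suitably regular ones. It is shown in \cite{GHW}, by time reversal, that a matching lower bound would force the energy equality for weak solutions of the Navier--Stokes equations with forces in $L^2_tH^{-1}_x$.

The energy equality is itself an old problem. Leray's solutions \cite{Leray} are only known to satisfy an inequality. Equality holds under additional regularity \cite{Lions60,CCFS}, and concentration of energy is excluded under conditions on the rate of blow-up \cite{LS}. Convex integration gives solutions that violate the equality, also for $\alpha<5/4$ \cite{BV,LT}, but does not place them in the energy class. The non-unique Leray--Hopf solutions of \cite{ABC} satisfy the equality, and the anomalous dissipation of \cite{BD} concerns the limit of vanishing viscosity. The closest result known to us is due to Cheskidov and Luo \cite{CL}. They obtain a loss of energy at fixed viscosity with forces just outside $L^2_tH^{-1}_x$. Such forces have infinite action.

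We show that the energy equality fails inside the class $L^2_tH^{-1}_x$, and that for both questions the threshold is exactly $\alpha=5/4$.

\subsection{Setting and Concept}\label{sec:setting}

Let $\T^3=(\R/2\pi\mathbb Z)^3$ and $\alpha\ge1$. Let $H$ be the space of divergence-free fields in $L^2(\T^3;\R^3)$ with mean zero, and let $\Pi$ be the orthogonal projection onto $H$. Put
\[
A=(-\Delta)^\alpha,\qquad V=D(A^{1/2}),\qquad \|u\|_V=\|A^{1/2}u\|_H,\qquad B(u)=\Pi\dv(u\otimes u).
\]
Then $V\subset H\subset V^*$ is a Gelfand triple. The \emph{energy class} $\cL_T$ consists of the weakly continuous paths $[0,T]\to H$ that lie in $L^2(0,T;V)$. The skeleton equation is
\begin{equation}\label{eq:skel}
\cE(u)+Au=f,\qquad \cE(u):=\partial_tu+B(u),\qquad f\in L^2(0,T;V^*),
\end{equation}
in the sense of distributions. A solution $u\in\cL_T$ is \emph{Leray--Hopf} if
\begin{equation}\label{eq:EI}
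\tfrac12\|u(t)\|_H^2+\int_s^t\|u\|_V^2\le\tfrac12\|u(s)\|_H^2+\int_s^t\<f,u\>
\end{equation}
for $s=0$ and almost every $s>0$, and all $t\ge s$. The \emph{energy equality} is \eqref{eq:EI} with equality.

Let $\Pi_N$ be the projection of $H$ onto frequencies of modulus at most $N$. For a cylindrical Wiener process $\cW$ on $H$, consider the equation in $\Pi_NH$
\begin{equation}\label{eq:SDE}
\d X^\epsilon+\big[AX^\epsilon+\Pi_NB(X^\epsilon)\big]\d t=\sqrt{2\epsilon}\,A^{1/2}\Pi_N\,\d\cW,
\qquad N=N(\epsilon)\to\infty,\quad \epsilon N^{3+2\alpha}\to0 .
\end{equation}
The vector field $\Pi_NB$ preserves volume and the norm of $H$. So the invariant measure is the centred Gaussian measure with covariance $\epsilon\Pi_N$, and these measures have the rate function $\frac12\|\cdot\|_H^2$. From now on $X^\epsilon$ is the stationary solution. The Freidlin--Wentzell action is
\[
\cI_T(u)=\tfrac12\|u(0)\|_H^2+\tfrac14\int_0^T\|\cE(u)+Au\|_{V^*}^2\,\d t
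\]
for $u\in\cL_T$, and $\cI_T(u)=+\infty$ otherwise. The quasi-potential $\mathcal U(\phi)$ is the infimum of $\frac14\int_{-\infty}^0\|\cE(u)+Au\|_{V^*}^2\d t$ over paths that are locally in the energy class, with $u(0)=\phi$ and $\|u(t)\|_H\to0$ as $t\to-\infty$.

\subsection{Main results}

Our first result concerns the skeleton equation.

\begin{theorem}\label{thm:main}
Let $1\le\alpha<5/4$ and $0<\gamma<1/10$. There are a time $T_*\in(0,\gamma)$, a force $f\in L^2(0,\infty;V^*)$ that vanishes after $T_*$, and a Leray--Hopf solution $u$ of \eqref{eq:skel} on $[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] $u\in C([0,T_*);H^k)$ for every $k$. Every Leray--Hopf solution with the same force and initial datum equals $u$ on $[0,T_*]$.
\item[(ii)] $\int_0^\infty\big(\|f\|_{V^*}^2+\|u\|_V^2\big)\,\d t\le\gamma$.
\item[(iii)] $\big|\|u(t)\|_H^2-1\big|\le\gamma$ for $t<T_*$, and $\|u(t)\|_H^2\le\gamma$ for $t\ge T_*$.
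\item[(iv)] As $t\uparrow T_*$, the measures $|u(t)|^2\d x$ converge weakly to $|u(T_*)|^2\d x$ plus a point mass at the origin of weight at least $1-2\gamma$.
\end{enumerate}
In particular the energy equality fails on $[0,T_*]$.
\end{theorem}

Since $u(0)$ is smooth, a smooth force can produce it from rest. So the equality also fails for a solution with zero initial datum. The reversed path $-u(T-\cdot)$, with $T>T_*$, is a solution in the energy class, with another small force, that violates even the energy \emph{inequality}. To our knowledge these are the first such examples with a force in $L^2_tV^*$.

\begin{theorem}\label{thm:LDP}
Let $\alpha\ge1$ and $T>0$, and consider the stationary solutions of \eqref{eq:SDE} in $C([0,T];H^{-1})$.
\begin{enumerate}
\item[(a)] If $\alpha\ge5/4$, they satisfy the LDP with the good rate function $\cI_T$, and $\mathcal U=\frac12\|\cdot\|_H^2$.
\item[(b)] If $\alpha<5/4$, the lower bound with $\cI_T$ fails. For every $\gamma<\min(T,1/10)$ there is an open set $\mathcal O$ with
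\[
\inf_{\mathcal O}\cI_T\le3\gamma,\qquad \P(X^\epsilon\in\mathcal O)\le e^{-(1-2\gamma)/(2\epsilon)}\quad\text{for all $\epsilon$ and $N$}.
\]
There is also a smooth $\phi\in H$ with $\|\phi\|_H^2\ge1-\gamma$ and $\mathcal U(\phi)\le2\gamma$.
\item[(c)] If $\alpha<5/4$, the failure is not repaired by discarding paths that are not Leray--Hopf. No LDP holds with a rate function that equals $\cI_T$ at all Leray--Hopf solutions of \eqref{eq:skel} and equals $\cI_T$ or $+\infty$ at every other path.
\end{enumerate}
\end{theorem}

Part (a) follows from the usual weak convergence method and is included to show that the threshold is sharp. Parts (b) and (c) follow from Theorem \ref{thm:main} by time reversal, as in \cite{GHW}. In kinetic theory, paths that do not conserve energy were used by Heydecker \cite{Hey} to disprove a predicted rate function.

\subsection{Key arguments and technical remarks}

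It suffices to find a field that loses its energy while $\int\|u\|_V^2$ and $\int\|\cE(u)\|_{V^*}^2$ are both small. We pass the energy through infinitely many cycles at shrinking scales, with summable contributions to the two integrals. This plan is inspired by the self-replicating mechanism of Tao \cite{Tao} for an averaged equation.

\begin{itemize}
\item \textbf{The cycle (Section \ref{sec:cycle}).} The energy sits in a slender jet. Regard the jet as two coaxial shells with masses in the ratio $1:3$, surrounded by heavy shells at rest. Elastic collisions between the shells move almost all of the energy into the innermost one and double its speed, as in the familiar experiment with stacked bouncing balls. The new jet then shortens by free streaming. It becomes more slender from cycle to cycle exactly when $\alpha<5/4$.

\item \textbf{Stresses that do no work (Section \ref{sec:waves}).} A collision is performed by turning the relative velocity of two shells through a half turn, by way of swirl. The required stress is orthogonal to the shear. The main step shows that such a stress can be produced at almost no cost. We use the Reynolds stress of fine cellular flows aligned with the shear. Their streamlines are closed, so they hardly exchange energy with the shear and can be kept for many shear times. The gain is the inverse of this lifetime.

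\item \textbf{Sources of the method.} Steady Euler flows were used as fast building blocks by De Lellis and Sz\'ekelyhidi \cite{DS}. Our linear calculation is the short-wave one of Lifschitz and Hameiri \cite{LH}, and our corrector is a crude form of the one known for transport in cellular flows \cite{FP}. The free streaming solves long-wave equations of Benney type \cite{Ben}. As we recall it, the forced blow-up announced in \cite{OAI} also drives a slender core by oscillatory pulses, but the energy of that core tends to zero. None of these results is needed in the proofs.

\item \textbf{Limitations.} The force is controlled only in $L^2_tV^*$, the space that corresponds to thermal noise. We obtain nothing about the energy equality for the unforced equations, or about the LDP for a fixed trace-class noise. We do not identify the true rate function on path space when $\alpha<5/4$.
\end{itemize}

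\subsection{Organization}

Section \ref{sec:prelim} fixes units and elementary estimates. Section \ref{sec:waves} constructs the oscillations, and Section \ref{sec:cycle} builds one cycle. Theorem \ref{thm:main} is proved in Section \ref{sec:skeleton} and Theorem \ref{thm:LDP} in Section \ref{sec:LDP}. Appendix \ref{sec:app} proves an estimate for the Leray projection of a slender jet.

\section{Preliminaries}\label{sec:prelim}

\subsection{Units and norms}

In Sections \ref{sec:prelim}--\ref{sec:skeleton} we fix $1\le\alpha<5/4$. Sections \ref{sec:prelim}--\ref{sec:cycle} describe the cycle with a large index $n$, in units in which the jet has radius and speed of order one. Put
\[
\theta=\theta_n=n^{-32},\qquad K=1/\theta,\qquad \nu=\theta^{13/8},\qquad\mu=\nu\delta .
\]
The jet has length of order $1/\delta$ and lives in the torus $R^{-1}\T^3$. Here $\delta$ and $R$ are any numbers with
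\begin{equation}\label{eq:range}
e^{-C_1n}\le R\le\delta\le e^{-c_1n},
\end{equation}
for fixed $c_1,C_1>0$. Constants $C$ never depend on $n$. A quantity is \emph{negligible} if it is exponentially small in $n$.

We identify the torus with a cube centred at the origin, write $x=(x_\perp,z)$, and use cylindrical coordinates $(r,\varphi,z)$. We also write
\[
\sigma=r^2,\qquad Z=\delta z,\qquad \tau=\delta t,\qquad \cC=\{\sigma\le2.2K,\ |Z|\le1\}.
\]
The notation $g=O_*(a)$ means that $g$ and each of its derivatives in $(x_\perp,Z)$ is bounded by $n^Ca$, with $C$ depending on the order. We call $g$ \emph{moderate} if $g=O_*(1)$.

Let $|g|_s=\delta^{1/2}\|g\|_{\dot H^s}$, the zero Fourier mode being ignored. The costs of dissipation and of error are
\[
\sD(u)=\mu\int|u|_\alpha^2\,\d t=\nu\int|u|_\alpha^2\,\d\tau,\qquad
\sE(g)=\frac1\mu\int|g|_{-\alpha}^2\,\d t=\frac1\nu\int|g/\delta|_{-\alpha}^2\,\d\tau .
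\]
The integrals are over the time interval under discussion, which always has length at most $1$ in $\tau$.

A \emph{column} is a smooth field $\bar u=r\Omega e_\varphi+We_z$ supported in $\cC$, where $\Omega$ and $W$ are functions of $(\sigma,Z)$. It need not be divergence free. With the convention $(\dv G)_i=\partial_jG_{ij}$, it satisfies
\begin{equation}\label{eq:column}
\dv(\bar u\otimes\bar u)+\nabla\bar p=\delta\,\partial_Z(W\bar u+\bar pe_z),\qquad \bar p=-\int_r^\infty r'\Omega^2\,\d r' .
\end{equation}
A pair $\Phi=(\Phi_1,\Phi_2)$ of radial fluxes, of angular and axial momentum, produces the force
\[
\sF[\Phi]=r^{-1}\partial_\sigma\Phi_1\,e_\varphi+\partial_\sigma\Phi_2\,e_z .
\]
Let $\Sigma=O_*(a)$ be a symmetric tensor supported in $\cC\cap\{r\ge n^{-C}\}$, whose cylindrical components depend only on $(r,Z)$. Integrating the radial component of its divergence from infinity gives
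\begin{equation}\label{eq:stress}
\dv\Sigma=\sF[\,2r^2\Sigma_{r\varphi},\,2r\Sigma_{rz}]+\text{a gradient}+O_*(\delta a),
\end{equation}
with all terms supported in $\cC$.

\subsection{Technical lemmas}

Put $p=2/\alpha\in(8/5,2]$.

\begin{lemma}\label{lem:norms}
\begin{enumerate}
\item[(a)] $\|\dv G\|_{\dot H^{-\alpha}}\le C\|G\|_{L^2_zL^p_\perp}$.
\item[(b)] If $g$ is supported in $\cC$, then $|g|_{-\alpha}\le n^C\delta^{-1/2}\|g\|_\infty$.
\item[(c)] If $g=g_\varphi e_\varphi+g_ze_z$ is a column and $\int_0^\infty g_z\,\d\sigma=0$ for all $Z$, then $g=\dv G$ with $G$ supported in $\cC$ and
\[
|G|\le C\Big|\int_r^\infty g_\varphi\,\d r'\Big|+\frac Cr\Big|\int_0^\sigma g_z\,\d\sigma'\Big| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is dual to the embedding $H^{\alpha-1}(\T^2)\subset L^{p'}(\T^2)$, applied for each $z$. Part (b) follows from $L^{6/(3+2\alpha)}(\T^3)\subset H^{-\alpha}(\T^3)$ and $|\cC|\le CK/\delta$. Both embeddings are scale invariant, so the constants do not depend on $R$. For (c), take
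\[
G=\Big(\int_r^\infty g_\varphi\Big)(e_r\otimes e_\varphi-e_\varphi\otimes e_r)+\frac1{2r}\Big(\int_0^\sigma g_z\Big)e_z\otimes e_r .\qedhere
\]
\end{proof}

The next lemma describes the potential flow that makes a column incompressible. It is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:q}
Let $We_z$ be a moderate column, and put
\[
q=\Pi(We_z)-We_z,\qquad \mathsf q=-\frac1{2r}\,\partial_Z\int_0^\sigma W\,\d\sigma' .
\]
Then
\begin{gather}
\|q-\delta\mathsf qe_r\|_\infty\le n^C\delta^{3/2},\label{eq:q1}\\
\delta^{1/2}\|q\|_{L^2}\le C\delta\sqrt n\,\Big(1+\sup_Z\int|\partial_ZW|\,\d\sigma\Big),\label{eq:q2}\\
\delta^{1/2}\|q\|_{L^4_zL^{2p}_\perp}^2\le n^C\delta^2 .\label{eq:q3}
\end{gather}
\end{lemma}

\section{Stresses that do no work}\label{sec:waves}

Let $\bar u(\tau)$ be a path of columns on an interval of length between $n^{-C}$ and $1$. Assume that $\bar u$ and $\partial_\tau\bar u$ are moderate.

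\begin{definition}\label{def:neutral}
Consider a flux $\Phi=(Gm,Gk)$ with $G=G(\sigma,Z,\tau)$, $m=m(\tau)$ and $k=k(Z,\tau)$. Assume that these functions and their $\tau$-derivatives are moderate, and that $m^2+k^2\ge n^{-C}$. The flux is \emph{neutral} if, for some $C$ and every $\tau$, the $n^{-C}$-neighbourhood $\mathcal N$ of $\supp G(\cdot,\tau)$ in the variables $(\sigma,Z)$ lies in $\cC\cap\{r\ge n^{-C}\}$, and
\begin{equation}\label{eq:neutral}
m\,\partial_r\Omega+k\,\partial_rW=0\quad\text{on }\mathcal N .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:waves}
Let $\Phi$ be a sum of two neutral fluxes. For large $n$ there is a field $\tilde u=\bar u+\bar u'+w$, continuous and piecewise $C^1$ in time and equal to $\bar u$ at both ends of the interval, such that
\begin{equation}\label{eq:waves}
\partial_t\tilde u+\dv(\tilde u\otimes\tilde u)=\partial_t\bar u+\dv(\bar u\otimes\bar u)-\delta\sF[\Phi]+\text{\rm a gradient}+g,
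\end{equation}
with $\sD(\bar u'+w)+\sE(g)\le\theta$. Here $\bar u'=O_*(\delta^{1/\alpha})$ is a column, and $w$ is smooth and divergence free with $|w|\le1$. Both are supported in the union of the sets $\mathcal N$.
\end{proposition}

\begin{proof}
We split the proof into five steps.

\textbf{Step 1. Pulses.} The letter $Q$ denotes bounds of the form $n^C$ that depend only on $\bar u$ and $\Phi$. Let $\sT=n^{C_0}$, where $C_0$ is chosen at the end. Bounds written $O_*$ may depend on $C_0$, but $Q$ does not. Define $\lambda$ by
\begin{equation}\label{eq:lambda}
\mu\,\sT\lambda^{2\alpha}=1 .
\end{equation}
Thus $\delta=\lambda^{-2\alpha}/(\nu\sT)$, and $\lambda$ is exponentially large.

Cut the $\tau$-interval into equal pieces of length $\Delta\in[\sT^{17}\lambda^{-2},2\sT^{17}\lambda^{-2}]$. Define $a>0$ by $\frac34a^2\sT=\Delta$, so that
\[
\sT^8/\lambda\le a\le2\sT^8/\lambda .
\]
In the variable $t$, each piece has length $\Delta/\delta\ge\nu\sT^{18}\ge4\sT$. Fix one piece and shift time so that it starts at $t=0$. Freeze $G,m,k$ at that time, and let $\bar u_0=r\Omega e_\varphi+We_z$ be the frozen column.

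For each of the two fluxes put $\kappa=(m^2/r^2+k^2)^{1/2}$. Take moderate cutoffs $\omega_0,\tilde\omega$ supported in $\mathcal N$, with $\omega_0=1$ on $\supp G$ and $\tilde\omega=1$ on $\supp\omega_0$. The functions $\omega_\pm=\frac12(\omega_0\mp G\kappa/(2r))$ satisfy $\omega_+^2-\omega_-^2=-G\kappa/(2r)$. We attach the pair $(m,k)$ to $\omega_+$ and the pair $(-m,-k)$ to $\omega_-$. Then $\Phi(0)$ is a sum of four terms of the form
\[
\Phi^i=-\frac{2r\omega^2}{\kappa}\,(m,k),
\]
each satisfying \eqref{eq:neutral}.

The term $\Phi^i$ is treated during the slot $[(i-1)\sT,i\sT]$. Fix $\psi,\tilde\psi\in C_c^\infty(0,1)$ with $\int\psi^2=1$ and $\tilde\psi=1$ on $\supp\psi$. Let $\psi_i(t)=\psi(t/\sT-i+1)$, define $\tilde\psi_i$ in the same way, and set
\begin{equation}\label{eq:saw}
\bar u'(t)=\sum_{i=1}^4\Big(\frac34a^2\int_0^t\psi_i^2-\delta t\Big)\sF[\Phi^i].
\end{equation}
This column is $O_*(\lambda^{-2})$ and vanishes at both ends of the piece.

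\textbf{Step 2. A cellular flow and its corrector.} On $\T^2$, with coordinates $y$ and average $\<\cdot\>$, let
\[
\Psi=\sin(y_1+y_2)\sin(2y_1-2y_2),\qquad v=(v_1,v_2)=(\partial_2\Psi,-\partial_1\Psi).
\]
Since $-\Delta_y\Psi=10\Psi$, the field $v\cdot\nabla v$ is a gradient. Direct calculation gives $\<v_1v_2\>=3/4$.

The components of $\{\Psi\ne0\}$ in the plane are rectangles. On each of them let $y_1^\circ$ be $y_1$ minus its value at the centre. Let $\mathsf h$ be smooth and even, equal to $0$ near $0$ and to $1$ outside $[-1,1]$, and put
\[
\chi=-\mathsf h(\sT^4\Psi)\,y_1^\circ .
\]
This function is smooth and periodic, and $\|\chi\|_{C^j}\le C_j\sT^{4j}$. It has mean zero, by the symmetry of each rectangle. Because $v\cdot\nabla\Psi=0$, we have
\[
v_1\chi=-\tfrac12\,v\cdot\nabla\big(\mathsf h(\sT^4\Psi)(y_1^\circ)^2\big),\qquad
v_1+v\cdot\nabla\chi=\big(1-\mathsf h(\sT^4\Psi)\big)v_1 .
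\]
The set $\{|\Psi|\le\sT^{-4}\}$ has measure at most $C\sT^{-4}\log\sT$. Interpolating between $L^2$ and $H^1$, we obtain
\begin{equation}\label{eq:cell}
\<v_1\chi\>=0,\qquad \|v_1+v\cdot\nabla\chi\|_{H^{1/8}(\T^2)}\le C\sT^{-3/2}(\log\sT)^{1/2}\le C/\sT .
\end{equation}
Write $\chi=\partial_1\xi_2-\partial_2\xi_1$ with $\xi=(-\partial_2,\partial_1)\Delta_y^{-1}\chi$.

\textbf{Step 3. The oscillation.} Fix a slot $i$. Use the orthonormal frame
\[
e_1=e_r,\qquad e_2=\kappa^{-1}\Big(\frac mr\,e_\varphi+k\,e_z\Big),\qquad e_3=e_1\times e_2 .
\]
Let $\tilde m=\lfloor\lambda m\rfloor/\lambda$, and define phases modulo $2\pi$ by
\[
y_1=\lambda\int_1^r\kappa\,\d r',\qquad
y_2=\lambda\Big(\tilde m\varphi+\frac1\delta\int_0^Zk\,\d Z'-(\tilde m\Omega+kW)t\Big).
\]
By \eqref{eq:neutral}, on $\mathcal N$ and for $t\le4\sT$,
\begin{equation}\label{eq:phases}
\nabla y_j=\lambda\kappa e_j+O_*(1),\qquad(\partial_t+\bar u_0\cdot\nabla)y_j=O_*(\lambda\delta)=O_*(\lambda^{-1}).
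\end{equation}
During this slot we set
\[
w=\curl\Big[\frac{a\omega\psi_i}{\lambda\kappa}\Psi(y)e_3+\frac{\tilde\omega\tilde\psi_i\beta}{(\lambda\kappa)^2}\big(\xi_1(y)e_1+\xi_2(y)e_2\big)\Big],
\]
where
\[
\beta=(r\partial_r\Omega\,e_\varphi+\partial_rW\,e_z)\cdot e_3-2\Omega\,e_z\cdot e_2 .
\]
Outside the slots we set $w=0$.

By a \emph{wave} we mean a smooth function of $(x_\perp,Z,t,y)$, supported in $\mathcal N$, periodic with mean zero in $y$, and evaluated at these phases. For waves, the notation $O_*$ refers to the function before evaluation and includes derivatives in $t$ and $y$. Derivatives of waves are waves. By \eqref{eq:phases},
\begin{equation}\label{eq:w}
w=w_1+w_2+\text{a wave }O_*(\lambda^{-2}),\qquad
w_1=a\omega\psi_i(v_1e_1+v_2e_2),\qquad w_2=\frac{\tilde\omega\tilde\psi_i\beta}{\lambda\kappa}\,\chi e_3 .
\end{equation}
Since $\lambda^{-1}\|\chi\|_{C^2}\le Ca$, we have $|w|\le Qa$ and $|\nabla^2w|\le Qa\lambda^2$ for large $n$. Interpolation and \eqref{eq:lambda} show that each slot contributes at most
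\begin{equation}\label{eq:Dslot}
\mu\sT\cdot Qa^2\lambda^{2\alpha}=Qa^2
\end{equation}
to $\sD(w)$.

We shall use that a moderate wave $g$ satisfies
\begin{equation}\label{eq:wavebound}
|g|_{-\alpha}\le Q\lambda^{-\alpha}\sup_{x_\perp,Z}\|g(x_\perp,Z,t,\cdot)\|_{H^{1/8}(\T^2)}+O_*(\lambda^{-10}).
\end{equation}
To see this, expand $g=\sum_{l\ne0}g_le^{il\cdot y}$. By \eqref{eq:phases}, $|\nabla(l\cdot y)|\ge2\lambda|l|/Q$. The spatial frequencies above $\lambda|l|/Q$ contribute at most $(Q/\lambda|l|)^\alpha|g_l|_0$ to the norm of the $l$-th term. These contributions are summed by Cauchy--Schwarz, since $\sum|l|^{-2\alpha-1/4}<\infty$. At the remaining frequencies the phase is non-stationary. Repeated integration by parts bounds their contribution by $O_*((\lambda|l|)^{-j})$ for every $j$.

\textbf{Step 4. The oscillating part of the error.} This is the wave
\[
\mathcal R=\partial_tw+\dv\big(\bar u_0\otimes w+w\otimes\bar u_0+w\otimes w-\<w\otimes w\>\big).
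\]
We compute it modulo gradients and waves $O_*(\lambda^{-2})$. By \eqref{eq:phases}, any term $(e_1\partial_{y_1}+e_2\partial_{y_2})\Theta$, with $\Theta$ a scalar wave $O_*(\lambda^{-1})$, may be dropped: to this accuracy it equals $\nabla(\Theta/(\lambda\kappa))$.

Let a dot denote the time derivative at fixed $y$. The phases are transported by $\bar u_0$, and $\dv\bar u_0=O_*(\delta)$. So the linear terms are
\[
\dot w+2\Omega\,e_z\times w+(w\cdot e_1)(r\partial_r\Omega\,e_\varphi+\partial_rW\,e_z).
\]
The last vector is parallel to $e_3$, by \eqref{eq:neutral}. Moreover
\[
e_z\times(v_1e_1+v_2e_2)=-(e_z\cdot e_2)\,v_1e_3+(e_z\cdot e_3)(\partial_1\Psi\,e_1+\partial_2\Psi\,e_2),
\]
and the second term may be dropped. Hence the linear terms reduce to
\[
\dot w_1+a\omega\psi_i\beta\,v_1e_3+\dot w_2+2\Omega\,e_z\times w_2 .
\]
The quadratic terms reduce to $\lambda\kappa a\omega\psi_i\,(v\cdot\nabla_y)(w_1+w_2)$. The part containing $w_1$ may be dropped, because $v\cdot\nabla v$ is a gradient in $y$. The part containing $w_2$ equals $a\omega\psi_i\beta\,(v\cdot\nabla\chi)e_3$. Altogether $\mathcal R$ reduces to
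\[
\mathcal R_0=\dot w_1+a\omega\psi_i\beta\,(v_1+v\cdot\nabla\chi)e_3+\dot w_2+2\Omega\,e_z\times w_2 .
\]
By \eqref{eq:cell}, the $H^{1/8}$ norm of $\mathcal R_0$ in $y$ is at most $Q(a/\sT+\sT^4/\lambda)\le Qa/\sT$. By \eqref{eq:wavebound} and \eqref{eq:lambda}, each slot therefore contributes at most
\begin{equation}\label{eq:Eslot}
\mu^{-1}\sT\cdot Q\lambda^{-2\alpha}a^2\sT^{-2}=Qa^2
\end{equation}
to $\sE(\mathcal R_0)$. The neglected waves $O_*(\lambda^{-2})$ are much smaller than $a/\sT$ and obey the same bound.

\textbf{Step 5. The mean part and the total cost.} By \eqref{eq:w} and \eqref{eq:cell}, the $(e_1,e_2)$ component of $\<w\otimes w\>$ is $\frac34a^2\psi_i^2\omega^2$ and its $(e_1,e_3)$ component is zero, up to $O_*(\lambda^{-3})$. So \eqref{eq:stress} gives
\[
\dv\<w\otimes w\>=-\tfrac34a^2\psi_i^2\,\sF[\Phi^i]+\text{a gradient}+\dv O_*(\lambda^{-3})+O_*(\delta\lambda^{-2}).
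\]
By \eqref{eq:saw}, the first term and $\partial_t\bar u'$ add up to $-\delta\sF[\Phi(0)]=-\delta\sF[\Phi(\tau)]+O_*(\delta\lambda^{-2})$.

Two groups of terms remain. The products of $\bar u'$ with $\bar u$ and with itself contribute a gradient plus $O_*(\delta\lambda^{-2})$, by \eqref{eq:column}. The products of $w$ with $\bar u+\bar u'-\bar u_0$ are tensors bounded by $n^C\lambda^{-3}$.

By Lemma \ref{lem:norms}(b), the forces $O_*(\delta\lambda^{-2})$ cost at most $n^C\delta^{-1}\lambda^{-4}$. The tensors of size $n^C\lambda^{-3}$ occur only during the slots, whose total duration is at most $4\sT/\Delta\le4\lambda^2$. By Lemma \ref{lem:norms}(a) they cost at most $n^C\mu^{-1}\lambda^{-4}$. Both costs are at most $n^C\lambda^{2\alpha-4}$, which is negligible. So is $\sD(\bar u')$.

There are at most $4/\Delta$ slots. By \eqref{eq:Dslot} and \eqref{eq:Eslot}, the total cost is at most $Qa^2/\Delta\le Q/\sT$, plus a negligible term. This is less than $\theta$ if $C_0$ is large enough.
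\end{proof}

\section{One cycle} \label{sec:cycle}

\subsection{Shells and jets}

In an elastic collision of two bodies on a line, momentum is conserved and the relative velocity changes sign. Consider four bodies with masses $s_1,\ 1-s_1,\ K,\ K$. We represent them by the consecutive intervals with end points
\[
0<s_1<s_2=1<s_3=1+K<s_4=1+2K .
\]

\begin{lemma}\label{lem:balls}
For large $K$ there are $s_1=\frac14+O(\theta)$, $c=2+O(\theta)$ and $c'=O(\theta)$ such that the following elastic collisions turn the velocities $(1,1,0,0)$ into $(c,0,0,c')$: bodies $1$ and $2$ as one block with body $3$; then $2$ with $3$; then $1$ with $2$; then $3$ with $4$. Bodies $3$ and $4$ have velocities $O(\theta)$ throughout, and $s_1c^2=1-O(\theta)$.
\end{lemma}

\begin{proof}
The outcomes of the first three collisions are smooth functions of $(s_1,\theta)$ up to $\theta=0$. At $\theta=0$ the first three velocities become successively $(-1,-1,0)$, $(-1,1,0)$ and $(3-4s_1,\,1-4s_1,\,0)$. The implicit function theorem gives an $s_1$ for which body $2$ stops. The last collision exchanges two velocities. Conservation of energy gives $s_1c^2+Kc'^2=1$.
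\end{proof}

Fix a smooth nonincreasing function $h$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. Put $h_\eta(x)=h((x-1)/\eta)$. We smooth a step function $F=\sum F_i1_{[0,s_i)}$ by
\[
F^\eta(x)=\sum F_i\,h_\eta(x/s_i).
\]
Then $F^\eta=F$ outside the layers $[(1-\eta)s_i,s_i]$, and $\int F^\eta$ is $\int F$ times a factor that depends only on $\eta$.

Fix an even function $\rho$, smooth and positive on $(-1,1)$ and nonincreasing in $|Z|$. We require $\rho=1$ for $|Z|\le3/4$, $\rho=1-|Z|$ near the end points, and $\rho=0$ outside. Put
\[
b_n(Z)=-Z\,h\big(1-\rho(Z)/\theta_n\big).
\]
Thus $b_n=-Z$ where $\rho\ge2\theta$, and $b_n=0$ where $\rho\le\theta$. The functions $b_n\rho^2$ and $b_n^2\rho^2$ are bounded in $C^2$, uniformly in $n$. The \emph{standard jet} is $\mathcal J_ne_z$, where
\[
\mathcal J_n(\sigma,Z)=b_n(Z)\,h_{\eta_n}\big(\sigma/\rho(Z)^2\big),\qquad\eta_n=\theta_n^{M_0}.
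\]
The constant $M_0$ is fixed in the next proof.

\begin{proposition}\label{prop:cycle}
Let $n$ be large and $\Lambda\in[1.4,1.6]$. There are $\tau_1\in(0,\frac12)$ and a field $\tilde u$, defined for $0\le\tau\le1$, supported in $\cC$ and bounded by $n^C$, with the following properties.
\begin{enumerate}
\item[(i)] $\tilde u(0)=\mathcal J_ne_z$. On each side of $\tau_1$, the field is $H^1$ in time with values in every $H^k$, and
\[
\tilde u(\tau_1-)-\tilde u(\tau_1+)=c\,\mathcal J_{n+1}\Big(\frac{\sigma}{s_1\Lambda},\Lambda Z\Big)e_z .
\]
\item[(ii)] $\tilde u$ is the sum of a divergence-free field with mean zero and a moderate column $We_z$ with $\int|\partial_ZW|\,\d\sigma\le C$.
\item[(iii)] For $\tau>\tau_1$ we have $\tilde u=We_z$ and $|W|\le C\theta$, and $W=0$ on $\{\sigma\le0.95K,\ |Z|\le3/4\}$.
\item[(iv)] With $q=\Pi\tilde u-\tilde u$, and with $\partial_t$ taken away from $\tau_1$,
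\[
\sD(\tilde u)+\sE\big(\Pi[\partial_t\tilde u+\dv(\tilde u\otimes\tilde u+\tilde u\otimes q+q\otimes\tilde u)]\big)\le C\theta^{1/8}.
\]
\end{enumerate}
\end{proposition}

The jump at $\tau_1$ is the jet handed to the next cycle. The rest of this section proves the proposition. We use the following bound, obtained by interpolation between $H^1$ and $H^2$:
\begin{equation}\label{eq:layer}
\|h_\eta(\sigma/S)\|^2_{\dot H^\alpha_\perp}\le CS^{1-\alpha}\eta^{1-2\alpha}\le CS^{1-\alpha}\eta^{-3/2}.
\end{equation}
Derivatives in $z$ of a moderate column make a negligible contribution to $\sD$.

\subsection{The collisions}\label{sec:coll}

Let $\eta=\eta_n$ and $\tau_0=\eta^{7/4}$. We perform the four collisions during $0\le\tau\le\tau_0$, each in time $\tau_0/4$. The exponents in bounds written $K^C$ do not depend on $M_0$.

Consider a collision between blocks $(x_-,x_0)$ and $(x_0,x_+)$. Let $M_\mp=\int\d x$ and $I_\mp=\int x\,\d x$, taken over the inner and the outer block respectively. Put $1/M=1/M_-+1/M_+$ and $1/I=1/I_-+1/I_+$. Let $d$ be the inner velocity minus the outer one before the collision. Let $\vartheta$ increase linearly in $\tau$ from $0$ to $\pi$, and set
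\[
P=Md(\cos\vartheta-1),\qquad J=\sqrt{MI}\,d\sin\vartheta .
\]
Add $P/M_-$ and $-P/M_+$ to the axial velocities of the two blocks, and give them the angular velocities $J/I_-$ and $-J/I_+$. This defines step functions $\hat W(x,\tau)$ and $\hat\Omega(x,\tau)$. Their jumps at $x_0$, inner value minus outer value, are
\begin{equation}\label{eq:jumps}
[\hat W]=d\cos\vartheta,\qquad[\hat\Omega]=\sqrt{M/I}\,d\sin\vartheta .
\end{equation}
At $\vartheta=\pi$ the rotation has stopped and the elastic collision is complete. Define the column
\[
\bar u=b_n(Z)\Big(\frac r\rho\,\hat\Omega^\eta(x,\tau)\,e_\varphi+\hat W^\eta(x,\tau)\,e_z\Big),\qquad x=\sigma/\rho(Z)^2 .
\]
The integral over $\sigma$ of its axial component is constant in time.

In this section a dot denotes $\partial_\tau$. Let $G_1,G_2$ be the continuous functions that vanish outside $(x_-,x_+)$, equal $1$ at $x_0$, and on each block are affine in $x^2$ and in $x$ respectively. Then $x\,\partial_\tau\hat\Omega=\dot JG_1'$ and $\partial_\tau\hat W=\dot PG_2'$. Without the smoothing, $\partial_\tau\bar u$ would therefore be the force produced by the flux
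\begin{equation}\label{eq:sharp}
b_n\big(\rho^3\dot JG_1,\ \rho^2\dot PG_2\big)=b_n\rho^3\,G_1\,\big(\dot J,\ \dot P/\rho\big)+b_n\rho^2\dot P\,(G_2-G_1)\,(0,1).
\end{equation}

We modify the two terms on the right near $x_-,x_0,x_+$. In the first, mollify $G_1$ near $x_0$ on the scale $K\eta$, and cut it off on that scale so that it vanishes within $10K\eta$ of $x_\pm$. In the second, cut off $G_2-G_1$ in the same way near all three points. Call the result $\Phi$.

Both terms of $\Phi$ are neutral. Near the support of the second, $\partial_r\Omega=\partial_rW=0$. The first has the direction
\[
(m,k)=\big(\cos\vartheta,\ -\sqrt{M/I}\,\sin\vartheta/\rho\big),
\]
where we alter $1/\rho$ on $\{\rho<\theta/2\}$ to make it moderate. Near its support the only shear is in the layer at $x_0$. There $(\partial_r\Omega,\partial_rW)$ is proportional to $([\hat\Omega]/\rho,[\hat W])$, so \eqref{eq:neutral} follows from \eqref{eq:jumps}.

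The column $\partial_\tau\bar u-\sF[\Phi]$ is bounded by $K^C/\tau_0$, and its axial component has integral zero. It is supported where $x$ is within $CK\eta$ of $x_-$, $x_0$ or $x_+$. Lemma \ref{lem:norms}(c) writes it as $\dv G$ with
\begin{equation}\label{eq:collerr}
\|G\|_{L^p_\perp}\le K^C\eta/\tau_0 .
\end{equation}
Indeed $|G|\le K^C\eta/\tau_0$, except near the axis when $x_-=0$. There $|G|\le K^C\eta^{1/2}/\tau_0$ on an area at most $CK\eta$, and $1/p\ge1/2$.

Apply Proposition \ref{prop:waves} to each collision. This defines $\tilde u$ on $[0,\tau_0]$, apart from an outer shell that is added in Section \ref{sec:outer}.

\subsection{Free streaming}

At time $\tau_0$ the field consists of a fast core and a slow shell, both without swirl. Put
\[
\tau'=\tau-\tau_0,\qquad \ell=1-c\tau',\qquad\tau_f=(1-1/\Lambda)/c,\qquad\tau_1=\tau_0+\tau_f,\qquad \varsigma=\tau'/\tau_f .
\]
For $\tau_0\le\tau<\tau_1$ let the core be $W_c=\mathsf b\,h_{\eta_c}(\sigma/S)$, where
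\begin{gather*}
\mathsf b=c\,\big[(1-\varsigma)b_n+\varsigma b_{n+1}\big](Z/\ell),\qquad S=s_1\,\rho(Z/\ell)^2/\ell,\\
\eta_c=(1-\varsigma)\eta_n+\varsigma\eta_{n+1}+\theta\,(\varsigma(1-\varsigma))^{3/5}.
\end{gather*}
For $\tau>\tau_1$ put $W_c=0$. For $\tau_0\le\tau\le1$ let the slow shell be
\[
W_d=c'b_n(Z)\Big[h_{\eta_d}\Big(\frac\sigma{s_4\rho^2}\Big)-h_{\eta_d}\Big(\frac\sigma{s_3\rho^2}\Big)\Big],\qquad\eta_d=\eta_n+\theta\,\tau'^{\,3/5}.
\]
The two supports are disjoint. The layers are thickened to keep the dissipation small. Since $\frac12<\frac35<\frac23$, both $\eta_c$ and $\eta_d$ satisfy
\begin{equation}\label{eq:eta}
\int\eta^{-3/2}\,\d\tau\le C\theta^{-3/2},\qquad\int\dot\eta^2\,\d\tau\le C\theta^2 .
\end{equation}
Write $\mathsf e(\tau)=\theta+|\dot\eta_c|+|\dot\eta_d|$, with $\dot\eta_c=0$ after $\tau_1$.

For a column with pressure $\bar p$ as in \eqref{eq:column}, define the momentum defect
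\[
\mathcal M(\sigma)=\partial_\tau\int_0^\sigma W+\partial_Z\int_0^\sigma(W^2+\bar p)-W\,\partial_Z\int_0^\sigma W .
\]
With $\mathsf q$ as in Lemma \ref{lem:q},
\begin{equation}\label{eq:defect}
\partial_\sigma\mathcal M=\partial_\tau W+\partial_Z(W^2+\bar p)+r^{-1}\partial_r(r\mathsf qW).
\end{equation}

We claim that the defect of the core alone satisfies
\begin{equation}\label{eq:Mbound}
|\mathcal M|\le C\mathsf e\,\min(1,\sigma/\theta^2).
\end{equation}
Write $x=\sigma/S$, $H_1=\int_0^xh_{\eta_c}$ and $H_2=\int_0^xh_{\eta_c}^2$. The two terms containing $xh_{\eta_c}^2\partial_ZS$ cancel, and
\[
\mathcal M=\partial_\tau(\mathsf bS)H_1-\mathsf b\,\partial_\tau S\,xh_{\eta_c}+\partial_Z(\mathsf b^2S)H_2-\mathsf b\,\partial_Z(\mathsf bS)\,h_{\eta_c}H_1+\mathsf bS\dot\eta_c\,\partial_\eta H_1 .
\]
Where $\rho(Z/\ell)\le2\theta$, we have $S=O(\theta^2)$, the derivatives of $S$ are $O(\theta)$, and those of $\mathsf b$ are $O(1/\theta)$. So each term obeys \eqref{eq:Mbound} there. Elsewhere $\mathsf b=-cZ/\ell$, and the conservation laws
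\[
\partial_\tau S+\partial_Z(\mathsf bS)=0,\qquad \partial_\tau(\mathsf bS)+\partial_Z(\mathsf b^2S)=0
\]
hold exactly. Hence
\[
\mathcal M=\partial_Z(\mathsf b^2S)(H_2-H_1)+\mathsf b\,\partial_\tau S\,h_{\eta_c}(H_1-x)+\mathsf bS\dot\eta_c\,\partial_\eta H_1 .
\]
This is $O(\eta_c+|\dot\eta_c|)$ and vanishes for $x\le1-\eta_c$. The claim follows.

\subsection{The outer shell}\label{sec:outer}

To use Lemma \ref{lem:norms}(c), we must balance the momentum in each cross-section exactly. Let $\mathcal M^\circ(Z,\tau)$ be the value at $\sigma=2.1K$ of the defect of $\bar u$ for $\tau<\tau_0$, and of $(W_c+W_d)e_z$ for $\tau>\tau_0$.

For $\tau<\tau_0$, it equals $\partial_Z(b_n^2\rho^2)$ times a function of $\tau$ bounded by $K^C$. So $|\mathcal M^\circ|+|\partial_Z\mathcal M^\circ|\le K^C$. For $\tau>\tau_0$, the slow shell contributes $b_n\rho^2$ times a function of $\tau$ of size $O(|\dot\eta_d|)$, plus $\partial_Z(b_n^2\rho^2)$ times one of size $O(\theta)$. The formulas for the core then give $|\mathcal M^\circ|\le C\mathsf e$ and $|\partial_Z\mathcal M^\circ|\le C(1+\mathsf e)$. If $M_0$ is large, it follows that
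\begin{equation}\label{eq:source}
\int_0^1\|\mathcal M^\circ\|_\infty\,\d\tau\le C\theta,\qquad\int_0^1\|\partial_Z\mathcal M^\circ\|_\infty\,\d\tau\le C .
\end{equation}

Fix $\zeta\in C_c^\infty(2.1,2.2)$ with $\int\zeta=1$, and solve
\[
\partial_\tau Y+\theta\|\zeta\|_{L^2}^2\,\partial_Z(Y^2)=-\mathcal M^\circ,\qquad Y(Z,0)=0 .
\]
Along characteristics, the derivative of $\partial_ZY$ is $-2\theta\|\zeta\|_{L^2}^2(\partial_ZY)^2-\partial_Z\mathcal M^\circ$. By \eqref{eq:source}, the solution therefore stays smooth in $Z$ for $\tau\le1$. It vanishes for $|Z|\ge1$, and
\[
|Y|\le C\theta,\qquad|\partial_ZY|\le C .
\]
Its higher $Z$-derivatives are moderate, by Gronwall's inequality and induction.

We add the shell $W_o=\theta\,Y\zeta(\theta\sigma)$ for all $0\le\tau\le1$. Its support is disjoint from everything else. The complete field is
\[
\tilde u=\bar u+\bar u'+w+W_oe_z\quad(\tau\le\tau_0),\qquad\tilde u=(W_c+W_d+W_o)e_z\quad(\tau\ge\tau_0).
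\]
By the choice of $Y$, the defect of $\bar u+W_oe_z$, and later that of $\tilde u$, vanishes for $\sigma\ge2.2K$.

Properties (i) and (iii) hold by construction. For (ii), note that $\int|\partial_Z(b_nh_\eta(\sigma/(s_i\rho^2)))|\,\d\sigma\le Cs_i$, while the velocity jumps at $s_3$ and $s_4$ are $O(\theta)$. The core and the outer shell contribute $O(1)$, and $\bar u'$ is negligible.

\subsection{The cost}

It remains to prove (iv).

\emph{The interval $\tau<\tau_0$.} Besides the cost $\theta$ of each application of Proposition \ref{prop:waves}, there are three contributions.
\begin{itemize}
\item By \eqref{eq:layer}, the dissipation is at most $K^C\tau_0\eta^{-3/2}=K^C\eta^{1/4}$.
\item By \eqref{eq:collerr} and Lemma \ref{lem:norms}(a), the error $\delta(\partial_\tau\bar u-\sF[\Phi])$ costs at most $K^C\eta^2/\tau_0=K^C\eta^{1/4}$.
\item The remaining errors are $\partial_tW_o\,e_z$, the right side of \eqref{eq:column} for the column $\bar u+W_oe_z$, and the terms containing $q$. The sum of the first two has zero axial integral, so Lemma \ref{lem:norms}(c) applies. The profile of $\bar u$ depends on $Z$ only by scaling, and the radial primitives of its quadratic expressions have Lipschitz constants at most $K^C$. So the resulting tensor is bounded by $K^C\delta$. For the same reason $|\mathsf q|\le K^C$, and \eqref{eq:q1} gives $|\tilde u\otimes q|\le K^C\delta$. These errors cost at most $K^C\tau_0$.
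\end{itemize}
We now fix $M_0$ so large that all three contributions are at most $\theta$.

\emph{The interval $\tau>\tau_0$.} Since $\int\rho^{2-2\alpha}\,\d Z<\infty$, the bounds \eqref{eq:layer} and \eqref{eq:eta} give
\[
\sD(\tilde u)\le C\nu\theta^{-3/2}=C\theta^{1/8}.
\]
By \eqref{eq:q1} and \eqref{eq:defect}, the error in (iv) is, before projection,
\[
\delta\,\partial_\sigma\mathcal M\,e_z+\delta^2\partial_Z(\mathsf qW)e_r+\dv G,
\]
where $G$ is supported in $\cC$ and $|G|\le n^C\delta^{3/2}$. The last two terms have negligible cost by Lemma \ref{lem:norms}.

The full defect still satisfies \eqref{eq:Mbound}. Indeed, each of the shells $W_i=W_d,W_o$ adds
\[
\partial_\tau\int_0^\sigma W_i+\partial_Z\int_0^\sigma W_i^2-W_i\,\partial_Z\int_0^\sigma W .
\]
This vanishes for $\sigma\le\theta^2$, and it is $O(\mathsf e)$ by (ii) and $|W_i|\le C\theta$. Since $\mathcal M=0$ for $\sigma\ge2.2K$, we get
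\[
\|\mathcal M/r\|_{L^p_\perp}\le C\mathsf e\,\big(K^{(\alpha-1)/2}+\sqrt{\log K}\big)\le C\mathsf e\,\theta^{-1/8}.
\]
By Lemma \ref{lem:norms} and \eqref{eq:eta}, the cost is at most $C\nu^{-1}\theta^{2-1/4}=C\theta^{1/8}$. This proves Proposition \ref{prop:cycle}. \qed

\section{The skeleton equation}\label{sec:skeleton}

We now prove Theorem \ref{thm:main}. In this section $x$ and $t$ are the physical variables, and $o(1)$ refers to $n_0\to\infty$.

\textbf{Step 1. The scales.} For $n\ge n_0$ we choose a radius $R_n$, a length $L_n$ and a speed $U_n$, and put
\[
\delta_n=R_n/L_n,\qquad t_n=L_n/U_n,\qquad E_n=U_n^2R_n^2L_n .
\]
We require $t_n=\nu_nR_n^{2\alpha}$, where $\nu_n=\theta_n^{13/8}$. This is equivalent to $R_n^{5/2-2\alpha}=\nu_n\delta_n^{3/2}E_n^{1/2}$.

Start with $\delta_{n_0}=e^{-n_0}$ and $E_{n_0}=(\pi\int Z^2\rho^2\,\d Z)^{-1}$. With $c$ and $s_1$ from Lemma \ref{lem:balls} at index $n$, set
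\[
U_{n+1}=cU_n,\qquad L_{n+1}=L_n/\Lambda_n,\qquad R_{n+1}^2=s_1\Lambda_nR_n^2,\qquad
\Lambda_n^{1+\alpha}=\frac{\nu_n}{\nu_{n+1}\,c\,s_1^\alpha}.
\]
The last formula preserves the requirement on $t_n$. As $n\to\infty$,
\[
\Lambda_n\to\Lambda_*=2^{(2\alpha-1)/(1+\alpha)}\in[2^{1/2},2^{2/3}),\qquad
\frac{\delta_{n+1}}{\delta_n}\to\Big(\frac{\Lambda_*^3}4\Big)^{1/2}<1 .
\]
The strict inequality is exactly the condition $\alpha<5/4$.

For large $n_0$ we therefore have $\Lambda_n\in[1.4,1.6]$ and $L_n\le1$, and \eqref{eq:range} holds with constants independent of $n_0$. Moreover $t_{n+1}\le t_n/2$, $t_{n_0}=o(1)$ and $E_n\le E_{n_0}$. The sequences $\delta_nU_n$ and $U_nR_n^{\alpha-1}$ grow by a factor at least $3/2$ at each step.

Let $\tilde u_n$ and $\tau_{1,n}$ be given by Proposition \ref{prop:cycle}. Put $T_{n_0}=0$, $T_{n+1}=T_n+\tau_{1,n}t_n$ and $T_*=\lim T_n$. Then $T_*-T_n\le t_n$, so we may define
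\[
u_n(x,t)=U_n\,\tilde u_n\Big(\frac x{R_n},\frac{(t-T_n)U_n}{R_n}\Big)\quad\text{for }T_n\le t\le T_*,
\]
and $u_n=0$ for $t<T_n$. Let $q_n=\Pi u_n-u_n$, and set
\[
u=\Pi\sum_nu_n=\sum_n(u_n+q_n).
\]

The jumps of $u_n$ and $u_{n+1}$ at $T_{n+1}$ cancel. So $u$ is locally $H^1$ on $[0,T_*)$ with values in every $H^k$. We have $2.2s_1\Lambda_nK_{n+1}<0.95K_n$ and $1/\Lambda_n<3/4$. Hence, for $j<n$ and $t>T_n$, the support of $u_n$ lies in the hole of $u_j$ described in Proposition \ref{prop:cycle}(iii). In particular the fields $u_n(t)$ have disjoint supports.

By scaling, $\int\|\cdot\|_V^2\d t$ for a velocity equals $E_n\sD$ in the units of cycle $n$. Likewise $\int\|\cdot\|_{V^*}^2\d t$ for a force equals $E_n\sE$. Since $\theta_n^{1/16}=n^{-2}$,
\begin{equation}\label{eq:diss}
\|u\|_{L^2(0,T_*;V)}\le C\sum_{n\ge n_0}n^{-2}=o(1).
\end{equation}

\textbf{Step 2. The error.} With $q=\sum q_n$,
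\begin{align*}
\cE(u)={}&\sum_n\Pi\big[\partial_tu_n+\dv(u_n\otimes u_n+u_n\otimes q_n+q_n\otimes u_n)\big]+\Pi\dv(q\otimes q)\\
&+\sum_n\sum_{j<n}\Pi\dv(u_n\otimes q_j+q_j\otimes u_n)+\sum_n\sum_{j<n}\Pi\dv(u_j\otimes q_n+q_n\otimes u_j).
\end{align*}
We estimate the four terms in $L^2(0,T_*;V^*)$, using Lemma \ref{lem:norms}(a) for the last three.

The first is at most $C\sum n^{-2}$, by Proposition \ref{prop:cycle}(iv).

For the second, \eqref{eq:q3} and scaling give $\|q_n\|^4_{L^4_tL^4_zL^{2p}_\perp}\le n^C\delta_n^2$. So the norm of $q$ in this space is $o(1)$.

For the third, the function $\mathsf q$ of cycle $j$ vanishes in the hole of $u_j$. By \eqref{eq:q1} and the growth of $\delta_jU_j$, on the support of $u_n$ we have
\[
\sum_{j<n}|q_j|\le\sum_{j<n}j^C\delta_j^{1/2}\,\delta_jU_j\le n^Ce^{-c_2n}\,\delta_nU_n
\]
for some $c_2>0$. In the units of cycle $n$, the $n$-th tensor is thus supported in $\cC$ and bounded by $n^Ce^{-c_2n}\delta_n$. Its cost is negligible.

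For the fourth, let $s=2/(\alpha-1)\in(8,\infty]$, so that $1/p=1/2+1/s$. For $t>T_n$, Proposition \ref{prop:cycle}(iii) gives
\[
\sum_{j<n}\|u_j\|_{L^\infty_zL^s_\perp}\le C\sum_{j<n}\theta_jU_j\Big(\frac{R_j^2}{\theta_j}\Big)^{(\alpha-1)/2}\le C\theta_n^{7/8}\,U_nR_n^{\alpha-1}.
\]
In the units of cycle $n$ this norm is at most $C\theta_n^{7/8}$. By H\"older's inequality, \eqref{eq:q2} and Proposition \ref{prop:cycle}(ii), the $n$-th term costs at most $Cn\theta_n^{7/4}/\nu_n=Cn^{-3}$. The square roots of these costs are summable.

We conclude that
\begin{equation}\label{eq:err}
\|\cE(u)\|_{L^2(0,T_*;V^*)}=o(1).
\end{equation}

\textbf{Step 3. The energy.} By \eqref{eq:q2}, $\|q_n(t)\|_{L^2}^2\le Cn\delta_n^2$. The choice of $E_{n_0}$ then gives $\|u(0)\|_H^2=1+o(1)$. Before $T_*$ we have $\frac{\d}{\d t}\|u\|_H^2=2\<\cE(u),u\>$. By \eqref{eq:diss} and \eqref{eq:err}, $\|u(t)\|_H^2=1+o(1)$ uniformly on $[0,T_*)$, and this function has a limit at $T_*$.

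After $T_{j+1}$, the field $u_j$ is continuous in $L^2$, and $\|u_j\|_{L^2}^2\le C\theta_j$. So the series defining $u(T_*)$ converges, and $\|u(T_*)\|_H=o(1)$. For $T_n\le t<T_{n+1}$ we have
\[
u(t)-u_n(t)=\Pi\sum_{j<n}u_j(t)+q_n(t),
\]
which tends to $u(T_*)$ in $L^2$ as $t\uparrow T_*$. The fields $u_n(t)$ are therefore bounded in $L^2$, and their supports shrink to the origin. Hence $u$ is weakly continuous at $T_*$, and all the missing energy concentrates at the origin.

\textbf{Step 4. Conclusion.} Put $f=\cE(u)+Au$ on $(0,T_*)$ and $f=0$ afterwards. Continue $u$ after $T_*$ by an unforced Leray--Hopf solution with datum $u(T_*)$. Its energy and its total dissipation are $o(1)$.

By weak continuity, \eqref{eq:skel} holds across $T_*$. The energy equality holds before $T_*$, and the energy jumps downwards at $T_*$. So $u$ is a Leray--Hopf solution. The uniqueness in (i) is the classical weak--strong uniqueness on $[0,T_*)$, together with weak continuity. Taking $n_0$ large gives $T_*<\gamma$ and (ii)--(iv). \qed

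\section{LDP for stationary solutions and invariant measures}\label{sec:LDP}

We prove Theorem \ref{thm:LDP}. For a path $u$ on $[0,T]$, let $\check u(t)=-u(T-t)$. Since $B$ is even,
\begin{equation}\label{eq:rev}
\big(\cE(\check u)+A\check u\big)(t)=\big(\cE(u)-Au\big)(T-t).
\end{equation}

\subsection{The case $\alpha<5/4$}

Let $u$ and $f$ be as in Theorem \ref{thm:main}, and let $\phi=-u(0)$. By \eqref{eq:rev},
\[
\cI_T(\check u)=\tfrac12\|u(T)\|_H^2+\tfrac14\int_0^T\|f-2Au\|_{V^*}^2\,\d t\le\tfrac12\gamma+2\gamma .
\]
Since $\phi$ is smooth, the set
\[
\mathcal O=\big\{v:\ \<v(T),\phi\>>\sqrt{1-2\gamma}\,\|\phi\|_H\big\}
\]
is open, and it contains $\check u$. The variable $\<X^\epsilon_T,\phi\>$ is centred Gaussian with variance at most $\epsilon\|\phi\|_H^2$. This gives the bound on $\P(X^\epsilon\in\mathcal O)$.

The energy inequality shows that $\|u(t)\|_H\to0$ as $t\to\infty$. So the path $t\mapsto-u(-t)$ is admissible for $\mathcal U(\phi)$, and $\mathcal U(\phi)\le2\gamma$. This proves (b).

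For (c), split the generator of \eqref{eq:SDE} into the Ornstein--Uhlenbeck part and the vector field $-\Pi_NB$. With respect to the invariant measure, the first is symmetric and the second antisymmetric. Time reversal thus changes the sign of $B$, and the map $x\mapsto-x$ changes it back. So $\check X^\epsilon$ and $X^\epsilon$ have the same law.

Suppose that an LDP holds with a rate function $\mathcal K$ as in (c). By uniqueness of rate functions,
\[
\mathcal K(\check u)=\mathcal K(u)=\cI_T(u)\in\big[\tfrac12(1-\gamma),\infty\big).
\]
But $\mathcal K(\check u)$ is either $+\infty$ or $\cI_T(\check u)\le3\gamma$. Since $\gamma<1/10$, this is a contradiction.

\subsection{The case $\alpha\ge5/4$}

The embeddings $H^{5/4}\subset L^{12}$ and $H^{1/4}\subset L^{12/5}$ give
\[
|\<u\otimes u,\nabla v\>|\le C\|u\|_H\|u\|_V\|v\|_V .
\]
Hence $B(u)\in L^2(0,T;V^*)$ for $u\in\cL_T$. Every solution of \eqref{eq:skel} in $\cL_T$ then satisfies the energy equality. By Gronwall's inequality it is determined by its datum and force.

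We use the criterion of Budhiraja and Dupuis \cite[Theorem 4.4]{BuD}. Let $X^\epsilon=\mathcal G^\epsilon(\sqrt\epsilon\,\cW)$ take values in a Polish space. Suppose that a map $\mathcal G^0$, defined on square-integrable controls, has two properties.
\begin{enumerate}
\item[(C1)] If predictable controls $g^\epsilon$ lie in a fixed ball of $L^2$ and converge in law to $g$ for the weak topology, then $\mathcal G^\epsilon(\sqrt\epsilon\,\cW+\int g^\epsilon)\to\mathcal G^0(g)$ in law.
\item[(C2)] $\mathcal G^0$ maps closed balls to compact sets.
\end{enumerate}
Then the LDP holds with the good rate function $\inf\{\frac12\|g\|_{L^2}^2:\mathcal G^0(g)=u\}$.

Take $\cW$ on $[-1,T]$, and realize the stationary datum as $X_0^\epsilon=\sqrt\epsilon\,\Pi_N(\cW_0-\cW_{-1})$. Let $\mathcal G^0(g)$ solve \eqref{eq:skel} with datum $\int_{-1}^0g$ and force $\sqrt2A^{1/2}g$. The resulting rate function is $\cI_T$.

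For the controlled process $X$, It\^o's formula reads
\[
\d\|X\|_H^2+2\|X\|_V^2\,\d t=\big(2\sqrt2\,\<g^\epsilon,A^{1/2}X\>+2\epsilon\operatorname{tr}(A\Pi_N)\big)\d t+2\sqrt{2\epsilon}\,\<A^{1/2}X,\d\cW\>.
\]
By assumption $\epsilon\operatorname{tr}(A\Pi_N)\to0$. So $X$ is bounded in probability in $L^\infty H\cap L^2V$, and the noise term $\sqrt{2\epsilon}A^{1/2}\Pi_N\cW$ tends to zero in $C([0,T];H)$. After subtracting that term, the time derivative is bounded in probability in $L^2V^*$.

The laws are therefore tight in $C([0,T];H^{-1})$, and by interpolation in $L^2H$. This allows us to pass to the limit in $B$, and uniqueness identifies the limit as $\mathcal G^0(g)$. This proves (C1). The same argument without noise proves (C2).

Finally, for any path admissible for $\mathcal U(\phi)$ with finite action, the energy equality gives
\[
\tfrac14\int_{-\infty}^0\|\cE(u)+Au\|_{V^*}^2=\tfrac14\int_{-\infty}^0\|\cE(u)-Au\|_{V^*}^2+\tfrac12\|\phi\|_H^2 .
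\]
The first term on the right vanishes for the reversal of the unforced solution with datum $-\phi$. So $\mathcal U(\phi)=\frac12\|\phi\|_H^2$. \qed

\appendix
\section{Analysis tools}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:q}]
The frequencies are $\xi=(\xi_\perp,\xi_3)\in R\mathbb Z^3$. The Fourier coefficients of $W$ satisfy
\[
|W_\xi|\le n^CR^3\delta^{-1}(1+|\xi_\perp|)^{-10}(1+|\xi_3|/\delta)^{-10}.
\]
Since $R\le\delta$, sums over $\xi$ are bounded by the corresponding integrals. The coefficients of $q$ are $-\xi\xi_3|\xi|^{-2}W_\xi$ when $\xi_\perp\ne0$, and $-e_zW_\xi$ when $\xi_\perp=0$.

Let $q^\circ=-\nabla_\perp\Delta_\perp^{-1}\partial_zW$, with the modes $\xi_\perp=0$ omitted. For $\xi_\perp\neq0$, the multipliers of $q$ and $q^\circ$ differ by at most $2(|\xi_3|/|\xi_\perp|)^{3/2}$. Summing, we obtain
\[
\|q-q^\circ\|_\infty\le n^C(\delta^{3/2}+R^2).
\]

Let $m_1=\sup_Z\int|\partial_ZW|\,\d\sigma$. On a fixed small dilation of the fundamental square, the gradient of the Green function of $R^{-1}\T^2$ differs from that of the plane by $O(R)$. Hence
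\[
|q^\circ-\delta\mathsf qe_r|\le C\delta Rm_1,
\]
and both fields vanish for $|Z|>1$. This proves \eqref{eq:q1}.

Next, $|\mathsf q|\le\min(m_1/r,n^C)$ and $\log(1/R)\le C_1n$. The last display therefore gives
\[
\delta^{1/2}\|q^\circ\|_{L^2}\le C\delta\sqrt n\,(1+m_1).
\]
For $\xi_\perp\ne0$, the multiplier of $q$ is no larger in modulus than that of $q^\circ$. The modes $\xi_\perp=0$ contribute at most $CR\sup_Z\int|W|\,\d\sigma\le C\delta m_1$. This proves \eqref{eq:q2}.

Apply \eqref{eq:q2} to $W$ and to $\partial_ZW$. This gives $\|q\|_{L^2}\le n^C\delta^{1/2}$ and $\|\partial_zq\|_{L^2}\le n^C\delta^{3/2}$. Consequently
\[
\|q\|^2_{L^\infty_zL^2_\perp}\le R\|q\|_{L^2}^2+2\|q\|_{L^2}\|\partial_zq\|_{L^2}\le n^C\delta^2 .
\]
Also $\|q\|_\infty\le n^C\delta$, so $\|q\|_{L^\infty_zL^s_\perp}\le n^C\delta$ for $2\le s\le\infty$. H\"older's inequality with $1/p=1/2+1/s$ gives \eqref{eq:q3}.
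\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, \emph{Ann. of Math.} 196 (2022).
\bibitem{BFZ} R. Bai, C. Feng, H. Zhao, Variational exponential estimates and stationary large deviations for SPDEs, arXiv:2611.05830.
\bibitem{Ben} D. J. Benney, Some properties of long nonlinear waves, \emph{Stud. Appl. Math.} 52 (1973).
\bibitem{BD} E. Bru\`e, C. De Lellis, Anomalous dissipation for the forced 3D Navier--Stokes equations, \emph{Comm. Math. Phys.} 400 (2023).
\bibitem{BC} Z. Brze\'zniak, S. Cerrai, Large deviations principle for the invariant measures of the 2D stochastic Navier--Stokes equations on a torus, \emph{J. Funct. Anal.} 273 (2017).
\bibitem{BV} T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019).
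\bibitem{BuD} A. Budhiraja, P. Dupuis, A variational representation for positive functionals of infinite dimensional Brownian motion, \emph{Probab. Math. Statist.} 20 (2000).
\bibitem{CD} S. Cerrai, A. Debussche, Large deviations for the two-dimensional stochastic Navier--Stokes equation with vanishing noise correlation, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).
\bibitem{CP} S. Cerrai, N. Paskal, Large deviations principle for the invariant measures of the 2D stochastic Navier--Stokes equations with vanishing noise correlation, \emph{Stoch. PDE Anal. Comput.} 10 (2022).
\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy, Energy conservation and Onsager's conjecture for the Euler equations, \emph{Nonlinearity} 21 (2008).
\bibitem{CL} A. Cheskidov, X. Luo, Anomalous dissipation, anomalous work, and energy balance for the Navier--Stokes equations, \emph{SIAM J. Math. Anal.} 53 (2021).
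\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013).
\bibitem{FP} A. Fannjiang, G. Papanicolaou, Convection enhanced diffusion for periodic flows, \emph{SIAM J. Appl. Math.} 54 (1994).
\bibitem{GHW} B. Gess, D. Heydecker, Z. Wu, Landau--Lifshitz--Navier--Stokes equations: large deviations and relationship to the energy equality, arXiv:2311.02223.
\bibitem{Hey} D. Heydecker, Large deviations of Kac's conservative particle system and energy nonconserving solutions to the Boltzmann equation: a counterexample to the predicted rate function, \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{Leray} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, \emph{Acta Math.} 63 (1934).
\bibitem{LS} T. Leslie, R. Shvydkoy, The energy measure for the Euler and Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 230 (2018).
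\bibitem{LH} A. Lifschitz, E. Hameiri, Local stability conditions in fluid dynamics, \emph{Phys. Fluids A} 3 (1991).
\bibitem{Lions60} J.-L. Lions, Sur la r\'egularit\'e et l'unicit\'e des solutions turbulentes des \'equations de Navier Stokes, \emph{Rend. Sem. Mat. Univ. Padova} 30 (1960).
\bibitem{Lions69} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.
\bibitem{LTZ} Y. Liu, B. Tang, R. Zhang, Large deviation principles for stationary solutions and invariant measures of a class of SPDE with locally monotone coefficients, arXiv:2604.22461.
\bibitem{LT} T. Luo, E. S. Titi, Non-uniqueness of weak solutions to hyperviscous Navier--Stokes equations: on sharpness of J.-L. Lions exponent, \emph{Calc. Var. Partial Differential Equations} 59 (2020).
\bibitem{Mar} D. Martirosyan, Large deviations for invariant measures of the white-forced 2D Navier--Stokes equation, \emph{J. Evol. Equ.} 18 (2018).
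\bibitem{OAI} OpenAI, announcement of finite-time blow-up for the forced Navier--Stokes equations, 2026 (cited from memory).
\bibitem{QY} J. Quastel, H.-T. Yau, Lattice gases, large deviations, and the incompressible Navier--Stokes equations, \emph{Ann. of Math.} 148 (1998).
\bibitem{Tao} T. Tao, Finite time blowup for an averaged three-dimensional Navier--Stokes equation, \emph{J. Amer. Math. Soc.} 29 (2016).
\end{thebibliography}

\end{document}
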